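\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Vol}{Vol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{A Weyl law for the Betti numbers of random nodal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a Gaussian sum of the eigensections with eigenvalues at most $L$ of an elliptic operator of order $m$ on a closed $n$-manifold. Gayet and Welschinger bounded the expected Betti numbers of its zero set by multiples of $L^{n/m}$. We prove that each Betti number, divided by $L^{n/m}$, converges almost surely to a positive constant determined by the principal symbol. The remainder saves a power of $L$, and the fluctuations are $O(L^{n/2m})$ in every moment. For the Laplace--Beltrami operator in large dimension, we show that the Gayet--Welschinger constant is sharp up to a factor $e^{O(n)}$ in the bulk of the degrees, and we find the logarithmic asymptotics of the Nazarov--Sodin constant. The method also applies to Kostlan polynomials and to spherical harmonics.

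\medskip
Keywords: random nodal set, Betti numbers, spectral function, random matrix.

\textsc{Mathematics subject classification 2020}: 58J40, 60G60, 60D05, 60B20.
\end{abstract}

\section*{Introduction}

Throughout this paper, $M$ is a smooth compact manifold without boundary, of dimension $n\geq2$. It carries a smooth positive measure $|dy|$ and a real line bundle $E$ with a metric. We fix a classical (that is, polyhomogeneous) elliptic pseudo-differential operator $P$ of order $m>0$ on the sections of $E$, self-adjoint in $L^2$ and bounded from below. The space
$$U_L=\bigoplus_{\mu\leq L}\ker(P-\mu\,\mathrm{Id})$$
has dimension $N_L$ of order $L^{n/m}$, and the $L^2$-scalar product makes it a Gaussian probability space. We fix a field $\mathbb F$ and write $b_i=\dim H_i(s^{-1}(0);\mathbb F)$ for a random $s\in U_L$. Does $b_i$ obey a Weyl law, as $N_L$ does?

Gayet and Welschinger \cite{GW1} found the limit distribution of the critical points of a Morse function restricted to $s^{-1}(0)$, and deduced an upper bound for $\limsup L^{-n/m}\E(b_i)$. They later obtained a positive lower bound for the lower limit \cite{GW2}. For $b_0$, a limit exists by the work of Nazarov and Sodin \cite{NS1,NS2}. Their argument uses the fact that large components are few. It does not extend to higher Betti numbers, since a single component may carry most of the homology, see \cite{SW}. The result closest to ours is due to Wigman \cite{Wi}. He proved an asymptotic law for the Betti numbers of the components contained in a ball slightly larger than the wavelength, and left the global question open. The limit theorems of \cite{HL} likewise count only the components interior to a window.

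To state our result, we denote by $r_i(X)$ the rank of the natural map $H^i_c(X;\mathbb F)\to H^i(X;\mathbb F)$, for any manifold $X$. For a stationary Gaussian field $F$ on a vector space equipped with a Lebesgue measure, we set
\begin{equation}\label{beta}
\beta_i(F)=\sup_\Pi\frac{\E\, r_i(F^{-1}(0)\cap\Pi)}{\Vol(\Pi)},
\end{equation}
where $\Pi$ runs over the open parallelepipeds. Let $\sigma_P$ be the principal symbol of $P$. For $x\in M$, let $F_x$ be the field on $T_xM$ whose spectral measure is uniform on the symmetric compact set $K_x=\{\xi\in T_x^*M\mid\sigma_P(\xi)\leq1\}$. Measuring volumes in $T_xM$ by $|dy|$, we put
$$\beta_i(P)=\int_M\beta_i(F_x)\,|dy|(x).$$

\begin{thm}\label{main}
Let $i\in\{0,\dots,n-1\}$ and $\gamma=1/(20n+22)$. Then $0<\beta_i(P)<\infty$ and, as $L\to\infty$,
\begin{equation}\label{mean}
\E(b_i)=\beta_i(P)L^{\frac nm}+O\big(L^{\frac{n-\gamma}m}\big).
\end{equation}
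Moreover, for every $q\in[2,\infty)$,
\begin{equation}\label{fluct}
\big(\E|b_i-\E(b_i)|^q\big)^{1/q}=O\big(L^{\frac n{2m}}\big).
\end{equation}
\end{thm}

\begin{cor}\label{as}
Choose one Gaussian section in each of the distinct spaces $U_L$, with an arbitrary joint law. Then, almost surely, $L^{-n/m}b_i=\beta_i(P)+O(L^{-\gamma/m})$.
\end{cor}

By (\ref{fluct}), the variance of $b_i$ is $O(N_L)$. To our knowledge this is new even for $b_0$. Variance bounds of volume order for component counts are proved in \cite{BMM,Mc} for stationary fields with integrable covariance, and the covariance of $F_x$ is never integrable.

We next compare the limit with the upper bound of \cite{GW1}. For $\theta\in\{0,1\}$, let $A$ be a random real symmetric matrix of size $n-1$ with density proportional to $e^{-V_\theta}$, where
$$V_\theta(A)=\tfrac12\Tr A^2+\tfrac\theta6(\Tr A)^2.$$
Let $e^\theta_{i,n}$ be the expectation of $|\det A|\,\mathbf 1_{\{A\text{ has index }i\}}$, and set
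$$\kappa^1_{i,n}=\frac{e^1_{i,n}}{\sqrt{\pi^{n+1}(n+2)(n+4)^{n-1}}},\qquad \kappa^0_{i,n}=\frac{e^0_{i,n}}{\sqrt{\pi^{n+1}}}.$$
Let $F^1$ be the field on $\R^n$ whose spectral measure is the uniform probability on the unit ball. Let $F^0$ be the Bargmann--Fock field, with covariance $e^{-|z|^2/2}$. We write $\beta^\theta_{i,n}=\beta_i(F^\theta)$.

\begin{thm}\label{laplace}
If $P$ is the Laplace--Beltrami operator of a metric $g$ on $M$, or the Dirichlet-to-Neumann operator of a compact Riemannian manifold with boundary $(M,g)$, then $\beta_i(P)=\beta^1_{i,n}\Vol_g(M)$. There is an absolute constant $C$ such that, for all $n$, $i$ and $\mathbb F$,
$$\exp\Big(-\frac{Cn^2}{1+\min(i,n-1-i)}\Big)\,\kappa^1_{i,n}\leq\beta^1_{i,n}\leq\kappa^1_{i,n}.$$
Moreover, $\beta^1_{0,n}=\exp\big(-\frac14n^2\log n+O(n^2)\big)$.
\end{thm}

The upper bound is that of \cite{GW1}. The lower bound should be compared with the bound $\exp(-\exp(257n^{3/2}))$ of \cite{GW2}, which is the best explicit one that we know of. When $i/n$ stays in a compact subset of $(0,1)$, our two bounds differ by a factor $e^{O(n)}$.

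The method also covers two other classical ensembles. In the next statement, $c_i$ denotes Wigman's constant \cite{Wi} for $F^0$. It is the expected sum of the $i$-th Betti numbers of the components contained in a large ball, per unit volume.

\begin{thm}\label{kostlan}
Let $i\in\{0,\dots,n-1\}$ and $q\in[2,\infty)$.
\begin{enumerate}
\item For the zero set of a Kostlan polynomial of degree $d$ in the round $\R P^n$, $d^{-n/2}b_i$ converges to $\beta^0_{i,n}\Vol(\R P^n)$, almost surely and in $L^q$. The variance of $b_i$ is $O(d^{n/2})$, and $e^{-Cn}\kappa^0_{i,n}\leq\beta^0_{i,n}\leq\kappa^0_{i,n}$ with $C$ absolute.
\item If $1\leq i\leq n-2$, then $\beta^0_{i,n}>c_i$.
\item For the zero set of a Gaussian spherical harmonic of degree $\ell$ on $S^n$, $\ell^{-n}b_i$ converges to a constant, almost surely and in $L^q$. The variance of $b_i$ is $O(\ell^{n+1})$.
\end{enumerate}
\end{thm}

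The first two parts answer, for the Kostlan ensemble, the questions of \cite[\S1.2 and \S2.2]{Wi}: the limit exists, and in intermediate degrees it exceeds the local constant. For $n=2$, the third part improves the variance bound $O(\ell^{4-2/15})$ of \cite{NS1}, see \cite{NS3}, to $O(\ell^3)$. In the Euclidean analogue, \cite{BMM} obtains the exponent $7/2$.

Several tools come from elsewhere. The stability of nodal sets is used as in \cite{NS1,NS2}. The near additivity of Betti numbers was exploited for random geometric complexes in \cite{YSA,GTT}. Bounding the topology of a smooth zero set by polynomial approximation is an idea of Yomdin \cite{Yo}, see also \cite{LS}. Singular zeros appear as the pivotal points of topological functionals in \cite{BMR,BMM}.

Section \ref{s1} treats general Gaussian families of sections. Section \ref{s2} specializes to $U_L$ and proves Theorem \ref{main} and Corollary \ref{as}. Theorems \ref{laplace} and \ref{kostlan} are proved in Section \ref{s3}, and Section \ref{s4} lists what is left open. Two auxiliary lemmas are proved in the Appendix.

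\tableofcontents

\section{Betti numbers of the zero set of Gaussian sections}\label{s1}

We write $Z_f=f^{-1}(0)$ and $\|f\|_{C^k}=\sup|j^kf|$, where $j^kf$ is the vector of partial derivatives of order at most $k$. The $L^q$-norm of a random variable is $\|\cdot\|_q$. Gaussian fields are smooth, and centered unless a shift is displayed.

\subsection{Zero sets in a cubical grid}

For a locally compact space $X$, let $b_i^c(X)=\dim H^i_c(X;\mathbb F)$, in Alexander--Spanier cohomology with compact supports, and $b^c=\sum_ib_i^c$. If $Y\subset X$ is closed, the long exact sequence of the pair gives
\begin{equation}\label{les}
|b_i^c(X)-b_i^c(X\setminus Y)|\leq b^c(Y),\qquad |b^c(X)-b^c(X\setminus Y)|\leq b^c(Y).
\end{equation}
If $X_1,\dots,X_k$ are disjoint open subsets of a manifold $X$, the map $\bigoplus H^i_c(X_j)\to\bigoplus H^i(X_j)$ factors through $H^i_c(X)\to H^i(X)$. Hence
\begin{equation}\label{super}
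r_i(X)\geq r_i(X_1)+\dots+r_i(X_k).
\end{equation}
For a closed manifold, $r_i$ and $b_i^c$ both equal the $i$-th Betti number.

A \emph{cell} is an open face, of any dimension, of the tiling of $\R^n$ by unit cubes. All cubes denoted by $Q$ are open, with integer vertices and with sides parallel to the axes, and $Q_R=(0,R)^n$. Filtering by dimension, we get from (\ref{les}) that every compact union of cells $Y$ satisfies
\begin{equation}\label{cells}
b^c(Z_f\cap Y)\leq\sum_{c\subset Y}b^c(Z_f\cap c).
\end{equation}
We measure the transversality of $f$ to the cells by
$$\eta_Q(f)=\min_{c\subset\overline Q}\ \inf_{z\in c}|j^1(f_{|c})(z)|.$$

\begin{lem}\label{stab}
If $\|f-f'\|_{C^1(\overline Q)}<\eta_Q(f)$, then some diffeomorphism of $\overline Q$ preserves every cell and maps $Z_f\cap\overline Q$ to $Z_{f'}\cap\overline Q$.
\end{lem}

\begin{proof}
Put $f_t=f+t(f'-f)$ for $t\in[0,1]$. If $f_t(z)=0$ and $z$ lies in the cell $c$, then $\partial_jf_t(z)\neq0$ for some coordinate direction tangent to $c$. Near $(z,t)$, the vector field $\partial_t-(\partial_tf_t/\partial_jf_t)\partial_j$ is tangent to all cells and annihilates $f_t$. Away from the zeros we take $\partial_t$. We glue these fields by a partition of unity and integrate.
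\end{proof}

We use two classical facts. The first is Jackson's theorem for simultaneous approximation \cite{BBL}. If $f$ is smooth on a closed unit cube, $k\geq3$ and $t>0$, there is a polynomial $p$ with
\begin{equation}\label{jackson}
\|f-p\|_{C^2}\leq t,\qquad \deg p\leq C_k\big(1+\|f\|_{C^k}/t\big)^{\frac1{k-2}}.
\end{equation}
The second is Milnor's bound \cite{Mi}. A compact subset of $\R^n$ defined by non-strict polynomial inequalities whose degrees add up to $D$ satisfies $b^c\leq(D+2)^n$.

\begin{defin}\label{control}
A Gaussian field $f$ on a closed box, or on $\R^n$, is \emph{controlled} by the constants $(C_k)_{k\geq0}$ if, at every point $z$, we have $\E|j^kf(z)|^2\leq C_k$ for every $k$, and the covariance matrix of $j^1f(z)$ is at least $C_0^{-1}\mathrm{Id}$.
\end{defin}

In the rest of Section \ref{s1}, constants may depend on $n$, on the control constants, on the exponents $k,q$ and on the charts chosen below.

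\begin{lem}\label{moments}
Let $f$ be controlled on a closed unit cube $\overline Q$. For all $k$, all $q<\infty$, all $t>0$ and every cell $c\subset\overline Q$,
$$\big\|\,\|f\|_{C^k}\big\|_q\leq C,\qquad \Pb(\eta_Q(f)\leq t)\leq C\sqrt t,\qquad \|b^c(Z_f\cap c)\|_q\leq C.$$
\end{lem}

\begin{proof}
The first bound follows from the Sobolev embedding and the equivalence of Gaussian moments.

For the second, assume $t\leq1$ and put $\tau=t^{-1/(2n+2)}$. Let $c$ be a cell of dimension $l$. Suppose that $\|f\|_{C^2}\leq\tau$ and $\inf_c|j^1(f_{|c})|\leq t$. Then $|j^1(f_{|c})|\leq C\tau t$ on a subset of $c$ of $l$-dimensional volume at least $t^l/C$. Since $j^1(f_{|c})(z)$ has a bounded density, the set where this inequality holds has expected volume at most $C(\tau t)^{l+1}$. The event therefore has probability at most $C\tau^{n+1}t=C\sqrt t$. Moreover, $\Pb(\|f\|_{C^2}>\tau)\leq C\sqrt t$ by the first bound.

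For the third, apply (\ref{jackson}) with $t=\eta_Q(f)/2$. By Lemma \ref{stab}, $Z_f\cap c$ is homeomorphic to $Z_p\cap c$. Milnor's bound applies to $Z_p\cap\overline c$ and to $Z_p\cap(\overline c\setminus c)$, so that (\ref{les}) gives
$$b^c(Z_f\cap c)\leq C\big(1+\|f\|_{C^k}/\eta_Q(f)\big)^{\frac n{k-2}}.$$
By the first two bounds, this is bounded in $L^q$ once $k$ is large enough.
\end{proof}

\subsection{The Betti density of a stationary field}

\begin{prop}\label{density}
Let $F$ be a controlled stationary field on $\R^n$. Then $\beta_i(F)\leq C$ and, for every integer $R\geq1$,
\begin{equation}\label{rate}
\big|\E\, b_i^c(Z_F\cap Q_R)-\beta_i(F)R^n\big|\leq CR^{n-1}.
\end{equation}
If the support of the spectral measure has an interior point, then $\beta_i(F)>0$ for $0\leq i\leq n-1$.
\end{prop}

\begin{proof}
Put $a_R=R^{-n}\E\, b_i^c(Z_F\cap Q_R)$. Cut $\overline{Q}_{jR}$ into $j^n$ translates of $Q_R$ and their boundaries, which contain $O(j^nR^{n-1})$ cells. By (\ref{les}), (\ref{cells}) and Lemma \ref{moments}, $|a_{jR}-a_R|\leq C/R$. Comparing with $a_{RR'}$, we get $|a_R-a_{R'}|\leq C/R+C/R'$. Thus $a_R$ has a limit $a_\infty\leq C$, and $|a_R-a_\infty|\leq C/R$.

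Almost surely, $X=Z_F\cap\overline Q_R$ is a compact manifold with corners, hence homotopy equivalent to its interior $X^\circ=Z_F\cap Q_R$. The exact sequence $H^{i-1}(\partial X)\to H^i_c(X^\circ)\to H^i(X)$ gives
$$0\leq b_i^c(X^\circ)-r_i(X^\circ)\leq b^c(\partial X).$$
The right-hand side has expectation $O(R^{n-1})$. So $R^{-n}\E\, r_i(Z_F\cap Q_R)\to a_\infty$, and $a_\infty\leq\beta_i(F)$. Conversely, $Q_R$ contains $(1-o(1))R^n/\Vol(\Pi)$ disjoint translates of any given parallelepiped $\Pi$. Hence (\ref{super}) gives $a_\infty\geq\beta_i(F)$.

Assume now that the spectral support has an interior point. A compactly supported distribution that annihilates $F$ almost surely has an entire Fourier transform vanishing on an open subset of $\R^n$, so it is zero. The support of a centered Gaussian measure is a closed subspace, hence the law of $F$ has full support in $C^1(\overline Q_1)$. With positive probability, $Z_F\cap Q_1$ thus contains a hypersurface diffeomorphic to $S^i\times S^{n-1-i}$. In this case $r_i(Z_F\cap Q_1)\geq1$ by (\ref{super}).
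\end{proof}

The next lemma is proved in Appendix \ref{A1}.

\begin{lem}\label{compare}
Let $f$ and $f'$ be controlled fields on $[-1,R+1]^n$ whose covariance functions differ by at most $\delta$ everywhere. Then
$$\big|\E\, b_i^c(Z_f\cap Q_R)-\E\, b_i^c(Z_{f'}\cap Q_R)\big|\leq CR^{2n}\delta^{1/20}.$$
\end{lem}

\subsection{Mean Betti numbers}\label{charts}

Choose a smooth triangulation of $M$. In a simplex with barycentric coordinates $(t_0,\dots,t_n)$, the region where $t_j$ is the largest coordinate is identified with $[0,1]^n$ by $(t_k/t_j)_{k\neq j}$. We obtain finitely many embeddings $\phi_a:[0,1]^n\to M$, each extending to a neighbourhood of the cube. Their images cover $M$ and are glued along faces by isometries. For every integer $\lambda\geq1$, the maps $z\mapsto\phi_a(z/\lambda)$ therefore carry the cells of $[0,\lambda]^n$ to a partition of $M$, for which (\ref{cells}) remains true.

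Let $(U_L)$ be any family of finite dimensional spaces of smooth sections of metrized real line bundles over $M$, with Euclidean norms $|\cdot|$. Let $\lambda=\lambda(L)$ be integers tending to infinity. We trivialize the bundle by a unit section over each chart and write
$$h_a(z)=h(\phi_a(z/\lambda)),\qquad h\in U_L.$$
Let $s$ be the standard Gaussian vector of $U_L$. We call the family \emph{controlled} if, for large $L$, the fields $s_a$ are controlled on $[-1,\lambda+1]^n$ by constants independent of $L$. The $1$-jet map of $U_L$ is then onto at every point, so that $s$ vanishes transversally almost surely.

\begin{thm}\label{genmean}
Let $(U_L)$ be a controlled family. Let $F_{a,x}$, $x\in[0,1]^n$, be uniformly controlled stationary fields whose covariances $k_{a,x}(z)$ are continuous in $(x,z)$. Set
$$\delta_L(R)=\sup_{a,x}\ \sup_{z,z'\in[-2R,2R]^n}\big|\E\big(s_a(\lambda x+z)s_a(\lambda x+z')\big)-k_{a,x}(z-z')\big|.$$
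Then $\beta_i(F_{a,x})$ is continuous in $x$ and, for large $L$ and every integer $1\leq R\leq\sqrt\lambda$,
$$\Big|\lambda^{-n}\E(b_i)-\sum_a\int_{[0,1]^n}\beta_i(F_{a,x})\,dx\Big|\leq C\Big(\frac1R+R^n\delta_L(R)^{1/20}\Big).$$
\end{thm}

\begin{proof}
By (\ref{rate}) and Lemma \ref{compare}, $\beta_i(F_{a,x})$ is a uniform limit of continuous functions of $x$.

In each copy of $[0,\lambda]^n$, place $\lfloor\lambda/R\rfloor^n$ disjoint cubes $Q$ of side $R$. The complement of their images in $M$ is a closed union of $O(\lambda^n/R+R\lambda^{n-1})=O(\lambda^n/R)$ cells. By (\ref{les}), (\ref{cells}) and Lemma \ref{moments},
$$\Big|\E(b_i)-\sum_{a,Q}\E\, b_i^c(Z_{s_a}\cap Q)\Big|\leq C\lambda^n/R.$$
Whenever $\lambda x\in Q$, Lemma \ref{compare} and (\ref{rate}) give
$$\big|\E\, b_i^c(Z_{s_a}\cap Q)-R^n\beta_i(F_{a,x})\big|\leq CR^{n-1}+CR^{2n}\delta_L(R)^{1/20}.$$
We average over these $x$ and sum over the cubes. The uncovered part of $[0,1]^n$ has measure $O(R/\lambda)=O(1/R)$, and the result follows.
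\end{proof}

\subsection{Fluctuations}

In this subsection, sums over $(a,Q)$ run over all charts and all unit cubes of $[0,\lambda]^n$. Let $\Lambda_L$ be the least constant such that
\begin{equation}\label{Lambda}
\sum_{a,Q}\sup_Q|h_a|^2\leq\Lambda_L^2|h|^2\qquad\text{for all }h\in U_L.
\end{equation}

\begin{thm}\label{genfluct}
For a controlled family, $q\in[2,\infty)$ and large $L$,
$$\|b_i-\E(b_i)\|_q\leq C\Lambda_L\lambda^{n/2}.$$
\end{thm}

The function $\Phi(h)=\dim H_i(Z_h;\mathbb F)$ is locally constant outside a closed null subset of $U_L$. By (\ref{cells}) and Lemma \ref{moments}, $\Phi(s)$ has moments of all orders. For $0<\sigma\leq1$, its regularization $\Phi_\sigma(u)=\E\,\Phi(u+\sigma s)$ is thus a smooth function of $u\in U_L$. With $v=u+\sigma s$, let $\varphi_{a,z}$ be the density of $j^1v_a(z)$, and set
$$\rho_a(u,z)=\varphi_{a,z}(0)\,\E\big(|\det\nabla^2v_a(z)|\ \big|\ j^1v_a(z)=0\big),\qquad I^\sigma_{a,Q}(u)=\int_Q\rho_a(u,z)\,dz.$$

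\begin{lem}\label{gradient}
We have $|\nabla\Phi_\sigma(u)|^2\leq4\Lambda_L^2\sum_{a,Q}I^\sigma_{a,Q}(u)^2$.
\end{lem}

\begin{proof}
Fix $h\in U_L$ and $\ep>0$. By parametric transversality, for almost every $v$, the sections $v$ and $v+\ep h$ vanish transversally, and so does
$$(x,\tau)\in M\times[0,\ep]\mapsto j^1(v+\tau h)(x).$$
Let $J$ be the number of zeros of the latter. At such a zero, its Jacobian in a chart is $\pm h_a\det\nabla^2(v+\tau h)_a$, so that both factors are nonzero. It follows that $X=\{(x,\tau)\mid(v+\tau h)(x)=0\}$ is a smooth compact cobordism, on which $\tau$ is a Morse function with $J$ critical points. Up to homotopy, $X$ is obtained from either of its ends by attaching $J$ cells. Hence $|\Phi(v+\ep h)-\Phi(v)|\leq2J$.

The Kac--Rice formula \cite[Theorem 6.2]{AW} reads here
$$\E(J)=\sum_{a,Q}\int_0^\ep\int_Q|h_a(z)|\,\rho_a(u+\tau h,z)\,dz\,d\tau.$$
Since $\rho_a$ is continuous, dividing by $\ep$ and letting $\ep\to0$ gives
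$$|\langle\nabla\Phi_\sigma(u),h\rangle|\leq2\sum_{a,Q}I^\sigma_{a,Q}(u)\sup_Q|h_a|.$$
We conclude by the Cauchy--Schwarz inequality and (\ref{Lambda}).
\end{proof}

\begin{lem}\label{pivot}
There is $c>0$ such that, for all $k\geq3$, $u\in U_L$ and $0<\sigma\leq1$,
$$I^\sigma_{a,Q}(u)\leq\frac C\sigma\,e^{-c\,\eta_Q(u_a)^2/\sigma^2}\Big(1+\frac{\|u_a\|_{C^k(\overline Q)}}\sigma\Big)^{\frac n{k-2}}.$$
\end{lem}

\begin{proof}
By (\ref{jackson}), there is a polynomial $p$ with $\|u_a/\sigma-p\|_{C^2(\overline Q)}\leq1$, of degree at most $D=C(1+\|u_a\|_{C^k}/\sigma)^{1/(k-2)}$. Fix $z\in Q$ and put $y=|j^1u_a(z)|/\sigma$. Then $y\geq\eta_Q(u_a)/\sigma$ and $|\nabla p(z)|^2\leq2y^2+2$.

By Definition \ref{control}, $\varphi_{a,z}(0)\leq C\sigma^{-n-1}e^{-4cy^2}$ for some $c>0$. Given $j^1v_a(z)=0$, the matrix $\sigma^{-1}\nabla^2v_a(z)-\nabla^2p(z)$ is Gaussian, with mean $O(1+y)$ and bounded covariance. Expanding the determinant of a sum in minors, and absorbing $(1+y)^n$ in a factor $e^{-cy^2}$, we get
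$$\rho_a(u,z)\leq\frac C\sigma\,e^{-c\,\eta_Q(u_a)^2/\sigma^2}\sum_{|S|=|S'|}\big|\det(\partial_j\partial_lp(z))_{j\in S,\,l\in S'}\big|\,e^{-c|\nabla p(z)|^2}.$$
Here $S,S'\subset\{1,\dots,n\}$, and the empty minor equals $1$.

The minor indexed by $(S,S')$ is, up to sign, the Jacobian of the polynomial map $z\mapsto((\partial_jp)_{j\in S},(z_l)_{l\notin S'})$. By B\'ezout's theorem, a point has at most $D^n$ nondegenerate preimages under this map. By the area formula, the corresponding term has integral over $Q$ at most $D^n\int_{\R^S}e^{-c|\xi|^2}d\xi$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genfluct}]
Let $(W_t)$ be a standard Brownian motion in $U_L$, and put $\sigma=\sqrt{1-t}$. Then $\Phi_\sigma(W_t)$ is the conditional expectation of $\Phi(W_1)$ at time $t$, and it tends to $\Phi(W_1)$ in $L^q$ as $t\to1$. It\^o's formula and the Burkholder--Davis--Gundy and Minkowski inequalities give
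$$\|b_i-\E(b_i)\|_q^2\leq C\int_0^1\big\|\,|\nabla\Phi_\sigma(W_t)|\,\big\|_q^2\,dt\leq C\Lambda_L^2\sum_{a,Q}\int_0^1\|I^\sigma_{a,Q}(W_t)\|_q^2\,dt,$$
where we used Lemma \ref{gradient}.

Choose $k$ with $n/(k-2)\leq1/(8q)$, and apply Lemma \ref{pivot} to $u=W_t$, which has the law of $\sqrt t\,s$. By Lemma \ref{moments}, the last factor has $L^{2q}$-norm at most $C\sigma^{-1/(8q)}$. The exponential factor has $L^{2q}$-norm at most $C\sigma^{1/(4q)}$. This follows from the second bound of Lemma \ref{moments} when $t\geq1/2$, and is trivial otherwise. Hence
$$\|I^\sigma_{a,Q}(W_t)\|_q^2\leq C(1-t)^{-1+\frac1{8q}}.$$
This is integrable on $[0,1]$, and there are $O(\lambda^n)$ pairs $(a,Q)$.
\end{proof}

\section{Random sums of eigensections of an elliptic operator}\label{s2}

We return to the spaces $U_L$ of the Introduction. We take $\lambda=\lceil L^{1/m}\rceil$ and $|h|=\lambda^{n/2}\|h\|_{L^2}$. This normalization does not affect the law of the zero set.

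\subsection{The spectral function near the diagonal}

The covariance of $s$ is $\lambda^{-n}e_L$, where $e_L$ is the kernel of the orthogonal projection onto $U_L$. We work in a chart where $|dy|=w(y)\,dy$, with a unit trivialization of $E$. H\"ormander's theorem \cite[Theorems 4.4 and 5.1]{Ho}, see \cite[Appendix A.3]{GW1} for line bundles, states that uniformly near the diagonal
\begin{equation}\label{horm}
e_L(x,y)=\frac1{(2\pi)^n\sqrt{w(x)w(y)}}\int_{\sigma_P(y,\xi)\leq L}e^{\mathrm i\psi(x,y,\xi)}d\xi+O\big(L^{\frac{n-1}m}\big),
\end{equation}
where $\psi$ is real and $\psi(x,y,\xi)=\langle x-y,\xi\rangle+O(|x-y|^2|\xi|)$.

Let $K_{a,x}\subset\R^n$ be the set $K_{\phi_a(x)}$ read in the chart $\phi_a$, and put
$$k_{a,x}(z)=\frac1{(2\pi)^nw(x)}\int_{K_{a,x}}e^{\mathrm i\langle z,\xi\rangle}d\xi.$$
The stationary field $F_{a,x}$ with this covariance is a constant multiple of $F_{\phi_a(x)}$, read in the chart. These fields are uniformly controlled, since the sets $K_{a,x}$ lie between two fixed balls centered at the origin.

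\begin{prop}\label{verify}
The family $(U_L)$ is controlled, $\Lambda_L=O(1)$, and $\delta_L(R)\leq CR^2/\lambda$ for $1\leq R\leq\sqrt\lambda$.
\end{prop}

\begin{proof}
Elliptic estimates for the powers of $P$ and interpolation give $\|h\|_{H^k}\leq C_k\lambda^k\|h\|_{L^2}$ for $h\in U_L$. After rescaling, this reads $\|h_a\|_{H^k}\leq C_k|h|$. The Sobolev embedding on each unit cube of $[-1,\lambda+1]^n$ then yields
\begin{equation}\label{bern}
\sum_{a,Q}\|h_a\|^2_{C^k(\overline Q)}\leq C_k|h|^2.
\end{equation}
This bounds $\Lambda_L$. It also bounds $\E|\partial^\alpha s_a(z)|^2=\sup_{|h|=1}|\partial^\alpha h_a(z)|^2$.

Now apply (\ref{horm}) at the points $x+z/\lambda$ and $x+z'/\lambda$, with $z,z'\in[-2R,2R]^n$, and replace $\xi$ by $\lambda\xi$. The phase becomes $\langle z-z',\xi\rangle+O(R^2/\lambda)$. The values of $w$ are $w(x)+O(R/\lambda)$. The domain of integration differs from $K_{a,x}$ by a set of measure $O(R/\lambda)$, because $\sigma_P$ is smooth, positive and homogeneous and $L^{1/m}/\lambda=1+O(1/\lambda)$. Hence $\delta_L(R)\leq CR^2/\lambda$.

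In particular $\delta_L(1)\to0$. All derivatives of the covariances are uniformly bounded, so by interpolation this convergence also holds in $C^2$. The covariance of $j^1s_a(z)$ is therefore uniformly positive definite for large $L$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{as}}

By (\ref{beta}), the density $\beta_i(F)|dz|$ does not depend on the choice of linear coordinates $z$. Hence $\sum_a\int\beta_i(F_{a,x})\,dx=\beta_i(P)$, and this number is positive and finite by Proposition \ref{density}. We apply Theorem \ref{genmean} with $R=\lfloor\lambda^\gamma\rfloor$. Since $\gamma(n+\frac{11}{10})=\frac1{20}$, both error terms are $O(\lambda^{-\gamma})$, which proves (\ref{mean}). Theorem \ref{genfluct} gives (\ref{fluct}).

By (\ref{fluct}) with $q=8$ and Weyl's law, $\Pb(|b_i-\E(b_i)|>N_L^{3/4})=O(N_L^{-2})$. Distinct spaces $U_L$ have distinct dimensions, so these probabilities are summable. As $3n/4<n-\gamma$, the Borel--Cantelli lemma and (\ref{mean}) prove Corollary \ref{as}. \qed

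\section{Examples}\label{s3}

\subsection{The isotropic models in large dimension}

In this subsection all constants are absolute. We set $\iota=1+\min(i,n-1-i)$ if $\theta=1$, and $\iota=n$ if $\theta=0$.

\begin{prop}\label{lower}
For $\theta\in\{0,1\}$, we have $\beta^\theta_{i,n}\geq e^{-Cn^2/\iota}\kappa^\theta_{i,n}$.
\end{prop}

The constant $\kappa^\theta_{i,n}$ is the density of the critical points of a height function on the zero set, with a prescribed index. We show that such a point creates a homology class when it is close enough to a birth--death singularity. We then estimate the proportion of critical points for which this happens.

\subsubsection{Folds}

For $f:\R^n\to\R$, write $\nabla'f=(\partial_1f,\dots,\partial_{n-1}f)$ and
$$H=\nabla^2f(x)=\begin{pmatrix}A&v\\ v^t&w\end{pmatrix},$$
where $A$ has size $n-1$. If $A$ is invertible, let $u$ be the unit vector positively proportional to $(-A^{-1}v,1)$. Then $H(u,y)=0$ for $y\in\R^{n-1}\times\{0\}$, and $H(u,u)=u_n^2(w-\langle v,A^{-1}v\rangle)$. We use the operator norm for $A^{-1}$ and the Hilbert--Schmidt norm for $\nabla^kf$.

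\begin{defin}
Let $B>1$ and $\ep=B^{-10}$. A point $x$ is a \emph{$B$-fold of index $i$} of $f$ if:
\begin{enumerate}
\item $f(x)=0$, $\nabla'f(x)=0$, $A$ has index $i$ and $\|A^{-1}\|<B$;
\item $\|\nabla^3f\|<B$ and $\|\nabla^4f\|<B$ on the closed unit ball centered at $x$;
\item $-2\ep^2<\partial_uf(x)<-\ep^2$, \ $|\partial_u^2f(x)|<\ep$ \ and \ $6<\partial_u^3f(x)<7$.
\end{enumerate}
\end{defin}

\begin{lem}\label{folds}
Let $B$ be larger than a suitable absolute constant, and let $f$ vanish transversally. Then $b_i^c(Z_f\cap Q_R)$ is at least the number of $B$-folds of index $i$ in $[1,R-1]^n$.
\end{lem}

\begin{proof}
We first show that folds are more than $6\ep$ apart. Suppose that $x$ and $x+z$ are folds with $0<|z|\leq6\ep$. Write $z=tu+y$ with $y\in\R^{n-1}\times\{0\}$, where $u$ is the vector attached to $x$. Taylor's formula for $\nabla'f$ gives $|Ay|\leq B|z|^2$, so that $|y|\leq6B^{-8}|z|$ and $t\neq0$. The function $g(\tau)=f(x+\tau z)$ therefore satisfies $g'''=t^3(\partial_u^3f(x)+O(B^{-7}))$ on $[0,1]$, which has the sign of $t$. Since $g(0)=g(1)=0$,
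$$\int_0^1\tau(1-\tau)g'''(\tau)\,d\tau=g'(0)+g'(1)=tu_n\big(\partial_nf(x)+\partial_nf(x+z)\big).$$
But $\partial_nf<0$ at every fold, so the right-hand side has the sign of $-t$. This is a contradiction.

We next attach two linked spheres to a fold $x$. Let $\psi$ be the cubic Taylor polynomial of $t\mapsto f(x+tu)$. By condition 3, $|\psi|\leq16\ep^3$ on $[-2\ep,2\ep]$. At the points $-2\ep,-\ep/2,\ep/2,2\ep$, it has signs $-,+,-,+$ and absolute value at least $\ep^3/5$. For $|t|\leq2\ep$ and $|y|\leq\ep^{4/3}$,
$$f(x+tu+y)=\psi(t)+\tfrac12\langle Ay,y\rangle+O(B\ep^{10/3}),\qquad B\ep^{10/3}=B^{-7/3}\ep^3.$$
Let $D_-$ and $D_+$ be the closed balls of radius $\ep^{4/3}$ in the negative and positive spectral subspaces of $A$. On their boundaries, $|\langle Ay,y\rangle|\geq B^{7/3}\ep^3$. For large $B$, it follows that $f<0$ on $\Sigma_x^-$ and $f>0$ on $\Sigma_x^+$, where
$$\Sigma_x^-=x+\partial\big([-2\ep,\tfrac\ep2]u+D_-\big),\qquad \Sigma_x^+=x+\partial\big([-\tfrac\ep2,2\ep]u+D_+\big).$$
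These are spheres of dimensions $i$ and $n-1-i$. The flat disc bounded by $\Sigma_x^-$ meets $\Sigma_x^+$ transversally at the single point $x-\frac\ep2u$, so their linking number is $\pm1$. Spheres attached to different folds lie in disjoint balls of radius $3\ep$, and are unlinked.

The classes of the $\Sigma_x^+$ are thus independent in $\widetilde H_{n-1-i}(Q_R\cap\{f\geq0\};\mathbb F)$. As $Q_R$ is contractible, the Mayer--Vietoris sequence shows that $\widetilde H_{n-1-i}(Z_f\cap Q_R)$ surjects onto this space. Finally, $Z_f\cap Q_R$ is orientable, so that $H_{n-1-i}(Z_f\cap Q_R)\cong H^i_c(Z_f\cap Q_R)$.
\end{proof}

\subsubsection{Proof of Proposition \ref{lower}}

Let $\Pb_i$ be the probability measure proportional to $|\det A|e^{-V_\theta(A)}dA$ on the matrices of index $i$, and let $\E_i$ be its expectation. We write $T=\Tr A$ and denote the eigenvalues of $A$ by $\mu_j$. The next lemma is proved in Appendix \ref{A2}.

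\begin{lem}\label{ward}
We have
$$\E_i\Tr A^2\leq n^2,\qquad \theta\,\E_iT^2\leq Cn^2/\iota,\qquad \E_i\sum_j\log^+\frac{\sqrt\iota}{|\mu_j|}\leq Cn.$$
\end{lem}

\emph{The law of the jets.} Put $F(z)=F^\theta(\varrho z)$, where $2\varrho^4=(n+2)(n+4)$ if $\theta=1$ and $2\varrho^4=1$ if $\theta=0$. Then $\beta_i(F)=\varrho^n\beta^\theta_{i,n}$. The spectral measure $\nu$ of $F$ satisfies
$$\int\xi_1^2\xi_2^2\,d\nu=\tfrac12,\qquad \int|\xi|^{2k}d\nu\leq(Cn)^kk!.$$
In particular, $F$ is almost surely entire. Let $\omega_k=\int\xi_1^k\,d\nu$, so that $\omega_2^2=\frac12+\frac\theta{n+2}$ and $\omega_4=\frac32$. The number $\omega_6-\omega_4^2/\omega_2$ lies between two positive absolute constants, since it is positive for each $n$ and has a positive limit.

The derivatives of $F$ at $0$ of even order are independent of those of odd order. Given $F(0)=0$, the Hessian has covariance
$$\E(H_{jk}H_{j'k'})=\tfrac12(\delta_{jj'}\delta_{kk'}+\delta_{jk'}\delta_{kj'})-\tfrac\theta{n+2}\delta_{jk}\delta_{j'k'},$$
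hence density proportional to $\exp(-\frac12\Tr H^2-\frac\theta4(\Tr H)^2)$. Thus $A$ has density proportional to $e^{-V_\theta}$. Given $A$, the $v_j$ and $w$ are independent Gaussian variables. The $v_j$ are centered with variance $\frac12$, and $w$ has mean $-\theta T/3$ and variance $1-\theta/3$. Finally, for a fixed unit vector $u$,
$$\partial_u^3F(0)=-\frac{\omega_4}{\omega_2}\partial_uF(0)+\Big(\omega_6-\frac{\omega_4^2}{\omega_2}\Big)^{1/2}\zeta,$$
where $\zeta$ is standard Gaussian and independent of $\nabla F(0)$.

\emph{The density of folds.} At a zero of $(F,\nabla'F)$, the Jacobian of this map is $\pm\partial_nF\det A$. By the Kac--Rice formula, the expected number per unit volume of such zeros with $A$ of index $i$ is
$$(2\pi)^{-n/2}\omega_2^{-(n-1)/2}\,\E|\partial_nF(0)|\;e^\theta_{i,n}=\varrho^n\kappa^\theta_{i,n}.$$
The other conditions defining a fold are open, so the weighted Kac--Rice formula \cite[Theorem 6.4]{AW} applies to them by monotone convergence. Since $|\partial_nF|\geq\ep^2$ at a fold, the expected number of $B$-folds of index $i$ per unit volume is at least
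\begin{equation}\label{palm}
\varrho^n\kappa^\theta_{i,n}\,\frac{\ep^2}{\E|\partial_nF(0)|}\ \E_i\Big[\Pb\big(0\text{ is a $B$-fold}\ \big|\ F(0)=0,\ \nabla'F(0)=0,\ A\big)\Big].
\end{equation}

\emph{The conditional probability.} We take $B=e^{C'n}$, where $C'$ is large compared with the constants $C$ below, which do not depend on it. With $\Pb_i$-probability at least $\frac12$, each of the three variables of Lemma \ref{ward} is at most six times the stated bound. Fix such a matrix $A$. The third bound gives $\|A^{-1}\|\leq e^{Cn}<B$. We impose four conditions in turn, each probability being conditional on the previous choices.

(a) We ask that $v_j^2\leq|\mu_j|/\sqrt\iota$ for all $j$. This has probability at least
$$\prod_j\tfrac12\min\big(1,|\mu_j|/\sqrt\iota\big)^{1/2}\geq e^{-Cn}.$$
It implies $|v|^2\leq Cn^{3/2}$, $|\langle v,A^{-1}v\rangle|\leq n/\sqrt\iota$ and $|A^{-1}v|^2\leq n\|A^{-1}\|$. In particular, $u_n\geq e^{-Cn}\geq2\ep^2$.

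(b) We ask that $|w-\langle v,A^{-1}v\rangle|<\ep$. Since $\theta|T|\leq Cn/\sqrt\iota$, this has probability at least $\ep\, e^{-Cn^2/\iota}$. It implies $|\partial_u^2F(0)|<\ep$.

(c) We ask that $\partial_uF(0)=u_n\partial_nF(0)$ lie in $(-2\ep^2,-\ep^2)$, and that $\partial_u^3F(0)\in(6,7)$. The first condition confines $\partial_nF(0)$ to a subinterval of $[-1,0]$ of length at least $\ep^2$. Together they have probability at least $\ep^2/C$, and they imply $|\zeta|\leq C$.

(d) It remains to bound the third and fourth derivatives. Given $F(0)=0$, $\nabla F(0)$, $H$ and $\zeta$, the field is Gaussian with covariance at most that of $F$. Its mean has squared Cameron--Martin norm
$$\Tr H^2+\tfrac\theta2(\Tr H)^2+\partial_nF(0)^2/\omega_2+\zeta^2\leq Cn^2.$$
Hence the conditional expectation of $\|\nabla^kF(0)\|$ is at most $Cn\sqrt{(Cn)^kk!}$. On the unit ball, $\|\nabla^3F\|$ and $\|\nabla^4F\|$ are bounded by $\sum_kk^4\|\nabla^kF(0)\|/k!$. Since $\sum_kt^k/\sqrt{k!}\leq\sqrt2\,e^{t^2}$, this sum has conditional expectation at most $e^{Cn}$. It is thus less than $B$ with probability at least $\frac12$.

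When (a)--(d) hold, the origin is a $B$-fold of index $i$. As $n\leq n^2/\iota$, the quantity (\ref{palm}) is at least $e^{-C''n^2/\iota}\varrho^n\kappa^\theta_{i,n}$ with $C''$ absolute. By Lemma \ref{folds} and (\ref{rate}), it is at most $\beta_i(F)=\varrho^n\beta^\theta_{i,n}$. \qed

\subsection{The Laplace--Beltrami and Dirichlet-to-Neumann operators}

\begin{proof}[Proof of Theorem \ref{laplace}]
The principal symbols are $|\xi|_g^2$ and $|\xi|_g$, so that $K_x$ is the unit ball in both cases. Hence $\beta_i(P)=\beta^1_{i,n}\Vol_g(M)$. For the Laplace--Beltrami operator, \cite[Corollary 0.3]{GW1} gives $\limsup L^{-n/2}\E(b_i)\leq\kappa^1_{i,n}\Vol_g(M)$, which is the upper bound. The lower bound is Proposition \ref{lower}.

These two bounds give $\log\beta^1_{0,n}=\log e^1_{0,n}+O(n^2)$. With $dA=\prod_{j\leq k}dA_{jk}$, we have $\int e^{-V_1}dA=e^{O(n^2)}$. On positive definite matrices, $T^2/6\leq V_1\leq2T^2/3$. The measure $\det A\,dA$ is homogeneous of degree $D=(n-1)(n+2)/2$. Therefore
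$$e^1_{0,n}=e^{O(n^2)}\int_{A>0}\det A\;e^{-T^2}dA=e^{O(n^2)}\frac{\Gamma(D/2)}{\Gamma(D)}\int_{A>0}\det A\;e^{-T}dA.$$
The last integral is the Wishart integral $\pi^{(n-1)(n-2)/4}\prod_{j=1}^{n-1}\Gamma(\frac{j+3}2)$. By Stirling's formula, its logarithm is $\frac14n^2\log n+O(n^2)$, while that of $\Gamma(D/2)/\Gamma(D)$ is $-\frac12n^2\log n+O(n^2)$.
\end{proof}

\subsection{Kostlan polynomials and spherical harmonics}

\begin{proof}[Proof of Theorem \ref{kostlan}]
1. We lift the charts of $\R P^n$ to the unit sphere, where the covariance is $\langle x,y\rangle^d$, and take $\lambda=\lceil\sqrt d\,\rceil$. The rescaled covariances converge locally with all derivatives, uniformly in $x$, to $\exp(-\frac12|z-z'|_x^2)$, where $|\cdot|_x$ is the round metric in the chart. So the family is controlled, and $\delta_d(R)\to0$ for each $R$.

In $\R P^n$ we have $|\langle x,y\rangle|^d\leq\exp(-d\,\mathrm{dist}(x,y)^2/2)$. For any choice of one point in each unit cube, the covariance matrix of the values of $s$ thus has bounded absolute row sums, hence bounded norm. This says that $\Lambda_d=O(1)$.

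Theorem \ref{genmean}, with $d\to\infty$ and then $R\to\infty$, gives the limit of $d^{-n/2}\E(b_i)$. Theorem \ref{genfluct} and the Borel--Cantelli lemma give the variance bound and both modes of convergence. The lower bound on $\beta^0_{i,n}$ is Proposition \ref{lower}. The upper bound is the first theorem of \cite{GW3}, which in our normalization reads $\limsup d^{-n/2}\E(b_i)\leq\kappa^0_{i,n}\Vol(\R P^n)$.

2. Write $F=F^0$. Here $n\geq3$, so $Z_F$ almost surely has an unbounded component, by \cite{DRRV}. Call \emph{handle} a pair of spheres of dimensions $i$ and $n-1-i$ in a hypersurface that meet transversally at a single point. We claim that, with positive probability, an unbounded component of $Z_F$ contains a handle. We use a Cameron--Martin shift, in the spirit of \cite{Se}.

By Lemma \ref{moments} and the Borel--Cantelli lemma, almost surely
$$\inf_z\,(1+|z|)^{2n+2}|j^1F(z)|>0.$$
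For such a sample, take the connected sum of an unbounded component with a small copy of $S^i\times S^{n-1-i}$. The new hypersurface is the transversal zero set of $F+h_0$ for some $h_0\in C_c^\infty(\R^n)$.

Let $\mathcal D$ be a countable dense subset of the real Schwartz space, made of functions with compactly supported Fourier transform. Some $h\in\mathcal D$ satisfies $|j^1(h-h_0)|\leq\frac12|j^1(F+h_0)|$ everywhere. The zero sets of $f_t=F+h_0+t(h-h_0)$, $0\leq t\leq1$, are then carried to one another by the flow of $-\partial_tf_t\,\nabla f_t/|\nabla f_t|^2$, whose speed along them is at most $1$. So $Z_{F+h}$ has a handle on an unbounded component. As $\mathcal D$ is countable, this happens with positive probability for some fixed $h$. This $h$ lies in the Cameron--Martin space of $F$, so $F$ and $F+h$ have equivalent laws. The claim follows.

There are thus $R_0$ and $\alpha>0$ such that $Q_{R_0}$ contains a handle of an unbounded component with probability $\alpha$. Disjoint handles give independent homology classes, as their intersection numbers show. By stationarity and Poincar\'e duality, unbounded components contribute at least $\alpha\lfloor R/R_0\rfloor^n$ to $\E\, b_i^c(Z_F\cap Q_R)$. By Vitali's theorem, disjoint balls with radii tending to infinity fill a proportion $1-o(1)$ of $Q_R$. Hence the closed components in $Q_R$ contribute at least $(c_i-o(1))R^n$. By (\ref{rate}), $\beta^0_{i,n}\geq c_i+\alpha R_0^{-n}$.

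3. We take $\lambda=\ell$ and normalize $s$ to have variance one at each point. Its covariance is a polynomial of degree $\ell$ in each variable, bounded by $1$ on the sphere. Bernstein's inequality thus bounds all its rescaled derivatives. By the Mehler--Heine formula, the rescaled covariance converges to the Fourier transform of the uniform probability on the unit cotangent sphere. The $1$-jet of this limit field is nondegenerate. So the family is controlled, and $\delta_\ell(R)\to0$ for each $R$. Here $|h|^2$ is of order $\ell^{n-1}\|h\|_{L^2}^2$, so that the proof of (\ref{bern}) gives $\Lambda_\ell^2=O(\ell)$. We conclude as in part 1, since $(n+1)/2<n$.
\end{proof}

\section{Remaining questions}\label{s4}

The exponent $\gamma$ has not been optimized. It would be interesting to know whether (\ref{mean}) holds with $\gamma=1$, as Weyl's law does. We have proved neither a lower bound matching (\ref{fluct}) nor a central limit theorem.

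The constants $\beta^\theta_{i,n}$ are not given in closed form, although (\ref{rate}) approximates them by expectations in finite boxes. We also do not know whether unbounded components contribute to $\beta^1_{i,n}$. Our argument for $F^0$ uses both \cite{DRRV} and the full support of the spectral measure.

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{compare}}\label{A1}

By (\ref{les}), (\ref{cells}) and Lemma \ref{moments}, both Betti numbers have $L^2$-norm $O(R^n)$. We may thus assume $0<\delta\leq1$. Let $\chi$ be a cutoff function equal to $1$ on $\overline Q_R$ and supported in $(-1,R+1)^n$, with derivatives bounded independently of $R$. We view $\chi f$ and $\chi f'$ as functions on the torus $\R^n/(R+2)\mathbb Z^n$.

For $\Xi\geq1$, let $\varpi$ be the projection onto the frequencies of norm at most $\Xi$. Its rank is $O(R^n\Xi^n)$. The covariance operators $S$ and $S'$ of $\varpi(\chi f)$ and $\varpi(\chi f')$ satisfy $\|S-S'\|\leq CR^n\delta$. The square root is operator monotone, so that $\|\sqrt S-\sqrt{S'}\|^2\leq CR^n\delta$.

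We realize the two projections as $\sqrt S\zeta$ and $\sqrt{S'}\zeta$, with the same standard Gaussian vector $\zeta$, and extend this to a coupling of $f$ and $f'$ by means of conditional laws. We have $\E\|\chi f\|_{H^k}^2\leq C_kR^n$, and likewise for $f'$. With $l=n+1$ and $k>l$, it follows that
$$\E\|\chi(f-f')\|_{H^l}^2\leq CR^{2n}\Xi^{n+2l}\delta+C_kR^n\Xi^{2l-2k}.$$
Choose $\Xi^{n+2l}=\delta^{-1/2}$ and $2k-2l\geq n+2l$. The Sobolev embedding on unit cubes gives
$$\E\|f-f'\|^2_{C^1(\overline Q_R)}\leq CR^{2n}\delta^{1/2}.$$
For $t=\delta^{1/5}$, Markov's inequality and Lemma \ref{moments} then yield
$$\Pb\big(\|f-f'\|_{C^1(\overline Q_R)}\geq t\big)+\Pb\big(\eta_{Q_R}(f)\leq t\big)\leq CR^{2n}\delta^{1/10}.$$
Outside these two events, the Betti numbers agree by Lemma \ref{stab}. The Cauchy--Schwarz inequality ends the proof. \qed

\subsection{Proof of Lemma \ref{ward}}\label{A2}

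We use the loop equations of random matrix theory, see for instance \cite{Jo}. Under $\Pb_i$, the ordered eigenvalues have density proportional to
$$e^{-V_\theta}\prod_j|\mu_j|\prod_{j<k}|\mu_j-\mu_k|$$
on the cone $\mu_1<\dots<\mu_i<0<\mu_{i+1}<\dots<\mu_{n-1}$. This density vanishes on the boundary of the cone. For every Lipschitz vector field $X$, integration by parts thus gives
\begin{equation}\label{loop}
\E_i\Big[\sum_j\partial_jX_j+\sum_j\frac{X_j}{\mu_j}+\sum_{j<k}\frac{X_j-X_k}{\mu_j-\mu_k}\Big]=\E_i\sum_jX_j\Big(\mu_j+\frac{\theta T}3\Big).
\end{equation}

First take $X_j=\mu_j$. We get
$$\E_i\big(\Tr A^2+\theta T^2/3\big)=(n-1)(n+2)/2\leq n^2.$$
This proves the first bound, and the second one when $\theta=0$ or $i\in\{0,n-1\}$.

Next let $\theta=1$ and $1\leq i\leq n-2$. Take $X_j=-T^+$ for $j\leq i$ and $X_j=0$ otherwise. On the left of (\ref{loop}), the first sum is at least $-i$ and the other terms are nonnegative. Hence, with norms taken under $\Pb_i$,
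$$\frac i3\|T^+\|_2^2\leq i+\E_i\Big(T^+\sum_{j\leq i}|\mu_j|\Big)\leq i+n\sqrt i\,\|T^+\|_2.$$
So $\|T^+\|_2\leq Cn/\sqrt i$. Changing $A$ to $-A$ gives $\|T^-\|_2\leq Cn/\sqrt{n-1-i}$, and the second bound follows.

Finally, take $X_j=\max(-\delta,\min(\mu_j,\delta))$, and let $N_\delta$ be the number of eigenvalues in $(-\delta,\delta)$. All terms on the left of (\ref{loop}) are nonnegative, and their sum is at least $N_\delta+\binom{N_\delta}2\geq N_\delta^2/2$. The right-hand side is at most
$$\delta\big(n^{3/2}+\theta n\,\E_i|T|\big)\leq C\delta n^2/\sqrt\iota.$$
Therefore $\E_iN_\delta\leq Cn(\delta/\sqrt\iota)^{1/2}$, and
$$\E_i\sum_j\log^+\frac{\sqrt\iota}{|\mu_j|}=\int_0^{\sqrt\iota}\E_iN_\delta\,\frac{d\delta}\delta\leq Cn.$$
This is the third bound. \qed

\end{document}
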